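\documentclass[12pt]{amsart}
\usepackage{microtype,amsmath,amsthm,amssymb,parskip,geometry}
\usepackage[hidelinks]{hyperref}

\newcommand\Q{\mathbb{Q}}
\newcommand\ord{\mathrm{ord}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Two problems of Schinzel on primitive prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A prime factor of $a^n-b^n$ is \textsf{primitive} if it divides no earlier term of the sequence. In 1962, Schinzel showed that infinitely many terms have two primitive prime factors, and he posed two problems about terms with three. We solve both: for all coprime $a,b$ with $|a|>|b|>0$, infinitely many terms have at least three distinct primitive prime factors. We then prove that for almost all pairs $a,b$, three can be replaced by any prescribed number. The proofs are unconditional.
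\end{abstract}

\maketitle

\section{Introduction}
Let $a,b$ be coprime integers with $|a|>|b|>0$. For a prime $p\nmid ab$, let $\ord_p(a/b)$ be the order of $a/b$ in $\mathbb{F}_p^\times$. We call $p$ a \textsf{primitive prime factor} of $a^n-b^n$ if $\ord_p(a/b)=n$; in that case $p\equiv1\pmod n$. We write $\omega_n(a,b)$ for the number of distinct primitive prime factors of $a^n-b^n$. How large can this number be made for infinitely many $n$?

By theorems of Zsigmondy \cite{Zs} and Birkhoff--Vandiver \cite{BV}, we have $\omega_n(a,b)\ge1$ for all $n>6$. Schinzel \cite{Sch} proved that $\omega_n(a,b)\ge2$ for all large $n$ in a certain arithmetic progression, on which the cyclotomic value $\Phi_n(a,b)$ splits into two ``Aurifeuillian'' factors. When $|ab|$ is a perfect power there are further algebraic factorizations. Schinzel \cite[p.~561]{Sch} asked:
\begin{enumerate}
\item[(a)] Does every pair $a,b$ admit an $n$ with $\omega_n(a,b)\ge3$?
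\item[(b)] Is there a pair $a,b$, with $|ab|$ not a perfect power, such that $\omega_n(a,b)\ge3$ for infinitely many $n$?
\end{enumerate}
(Another question from that paper, on the largest prime factor of $a^n-b^n$, was settled by Stewart \cite{St13}.)

Pomerance \cite{Pom} recently showed that $2^n-1$ infinitely often has three primitive prime factors counted with multiplicity. Assuming the $abc$ conjecture, he obtained three distinct ones, and so a conditional answer to (b). Our first theorem answers both questions.

\begin{thm}\label{thm:three}
Let $a,b$ be coprime integers with $|a|>|b|>0$. Then $\omega_n(a,b)\ge3$ for infinitely many $n$.
\end{thm}

As in \cite{Pom}, we start from a prime $p$ and take $n=\ord_p(a/b)$. One must then rule out that an Aurifeuillian factor is essentially a power of $p$. We do this with linear forms in logarithms and a gap in the divisors of $n$, a combination used by Stewart \cite{St75} to study the largest prime factor. The bounds for Fermat quotients in a very recent preprint of Jaswal \cite{Jas} would give another way to carry out this step.

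That construction supplies just one prime beyond those that algebra provides. To our knowledge, no pair with $|ab|$ not a perfect power was known to satisfy $\omega_n(a,b)\ge4$ infinitely often. Our main result is that any prescribed count is reached infinitely often by almost every pair.

\begin{thm}\label{thm:many}
For every positive integer $K$ there is a constant $c=c(K)>0$ with the following property. Let $b\ge1$ and $N\ge3$ be integers. For all but $O_K(N/(\log N)^c)$ of the integers $a\in(b,N]$ coprime to $b$, we have $\omega_n(a,b)\ge K$ for infinitely many $n$.
\end{thm}

The estimate is uniform in $b$. It therefore covers almost all of the sequences $a^n-1$, as well as almost all pairs with $0<b<a\le N$. We will also see that for every $K$ there are such pairs with $a$ and $b$ both prime (Remark \ref{rmk:primes}).

The primes in Theorem \ref{thm:many} come from the Maynard--Tao sieve \cite{May}. That sieve has been combined with Chebotarev conditions by Thorner \cite{Th}, and with conditions on multiplicative orders by Baker and Pollack \cite{BP}. Our difficulty is that $a/b$ has a different index modulo each of the primes sharing a given order. The corresponding Chebotarev sets are too thin for the sieve to find several primes in them at once. We instead make the primes \emph{avoid} thin Chebotarev sets that are built from the putative set of exceptional $a$.

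We expect $\omega_n(a,b)$ to be unbounded for every pair, but we do not prove this for any pair, since the exceptional set in Theorem \ref{thm:many} depends on $K$. In particular, we cannot decide whether $\omega_n(2,1)\ge4$ infinitely often.

\section{Preliminaries}
We write $\zeta_n$ for a primitive $n$th root of unity, $\Phi_n(X,Y)$ for the homogeneous $n$th cyclotomic polynomial, and $P^-(n)$ for the least prime factor of $n$. The first lemma is classical \cite{BV}.

\begin{lem}\label{lem:cyclo}
Let $a>b>0$ be coprime and let $n\ge3$. Then $\Phi_n(a,b)$ is coprime to $ab$. It is a product of powers of primitive prime factors of $a^n-b^n$, possibly multiplied by one prime dividing $n$.
\end{lem}

\begin{lem}\label{lem:abelian}
Let $q$ be an odd prime. If $\gamma\in\Q_{>0}$ is not a $q$th power in $\Q$, then it is not a $q$th power in any abelian extension of $\Q$.
\end{lem}
\begin{proof}
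The polynomial $X^q-\gamma$ is irreducible and has both real and nonreal roots. So none of its roots generates a normal extension of $\Q$.
\end{proof}

Next is a counting lemma familiar from work of Gupta and Murty \cite{GM}.

\begin{lem}\label{lem:GM}
Fix multiplicatively independent $\gamma_1,\dots,\gamma_s\in\Q_{>0}$. For $y\ge 1$, there are $O(y^{1+1/s})$ primes $p$ modulo which these numbers generate a subgroup of $\mathbb{F}_p^\times$ of order at most $y$.
\end{lem}
\begin{proof}
By the pigeonhole principle, such a prime divides the numerator of $\gamma_1^{e_1}\cdots\gamma_s^{e_s}-1$ for some nonzero integer vector with all $|e_i|\le y^{1/s}$. There are $O(y)$ of these numerators. Each is nonzero and has $O(y^{1/s})$ prime factors.
\end{proof}

For Theorem \ref{thm:three} we need a special case of the Baker--W\"ustholz theorem \cite{BW}.

\begin{prop}\label{prop:baker}
Let $\alpha_1,\dots,\alpha_4$ be positive integers, and let $e_1,\dots,e_4$ be integers with $|e_i|\le T$, where $T\ge3$. If $\Lambda=\sum_i e_i\log\alpha_i$ is nonzero, then
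\[ \log|\Lambda|\ge -C\log T\prod_{i=1}^4\log(3\alpha_i), \]
where $C$ is an absolute constant.
\end{prop}

We also need an estimate for divisors of shifted primes. It follows from Ford \cite[Theorems 1(v) and 6]{Ford}; see also Erd\H{o}s and Murty \cite{EM}.

\begin{prop}\label{prop:ford}
As $x\to\infty$, only $o(x/\log x)$ primes $p\le x$ are such that $p-1$ has a divisor in $(x^{1/3},x^{1/3}(\log x)^4]$.
\end{prop}

The remaining three results are used for Theorem \ref{thm:many}. A set of integral linear forms is \textsf{admissible} if no prime divides every value of their product.

\begin{prop}\label{prop:maynard}
For each $m\ge3$ there is a $k\ge m$ such that the following holds. Fix an admissible set of $k$ distinct linear forms $L_0,\dots,L_{k-1}$ with positive leading coefficients. There are constants $c_0>0$ and $0<\eta<1$ such that, for each large integer $x$, at least $c_0x/(\log x)^k$ integers $t\in[x,2x)$ satisfy
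\[ \#\{i: L_i(t)\text{ is prime}\}\ge m \quad\text{and}\quad P^-(L_0(t)\cdots L_{k-1}(t))\ge x^\eta. \]
\end{prop}
\begin{proof}
This is contained in Maynard's proof of \cite[Theorem 3.1]{May}. In detail, apply \cite[Proposition 6.1]{May} to the set of all positive integers and the set of all primes, with $B=1$ and $\theta=1/3$. Its hypothesis holds by the Bombieri--Vinogradov theorem. After normalization, the weights there form a probability measure on the integers $t\in[x,2x)$. For large fixed $k$, small fixed $\eta$ and large $x$, this measure has three properties.
\begin{itemize}
\item The mean number of primes among the $L_i(t)$ is at least $c_1\log k$, with $c_1>0$ absolute.
\item The $t$ with $P^-(\prod_i L_i(t))<x^\eta$ have total mass $O_k(\eta^2)$.
\item Every other $t$ has mass $O_{k,\eta}((\log x)^k/x)$.
\end{itemize}
Choose $k$ with $c_1\log k\ge m$. Then the $t$ giving at least $m$ primes have mass at least $1/k$. Now choose $\eta$ so that the mass in the second property is at most $1/(2k)$, and apply the third.
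\end{proof}

Let $F/\Q$ be a finite Galois extension with group $G$, and let $\mathcal C\subseteq G$ be a conjugacy class. We let $\pi_{\mathcal C}(y;d,e)$ count the unramified primes $p\le y$ with $p\equiv e\pmod d$ and Frobenius class $\mathcal C$. The following is due to Murty and Murty \cite[Theorem 7.3]{MM}.

\begin{prop}\label{prop:MM}
Suppose that $\mathcal C$ meets an abelian subgroup of index $h$ in $G$. Fix $0<\theta<1/\max\{h-2,2\}$ and $J>0$. Then
\[ \sum_{\substack{d\le y^\theta\\ F\cap\Q(\zeta_d)=\Q}}\ \max_{\gcd(e,d)=1}\left|\pi_{\mathcal C}(y;d,e)-\frac{\#\mathcal C}{\#G}\frac{\pi(y)}{\phi(d)}\right|\ll_{F,\theta,J}\frac{y}{(\log y)^J}. \]
\end{prop}

It is important for us that the range of $\theta$ depends only on $h$, and not on the degree of $F$.

The last result is Hall's mean value theorem \cite{Hall}, applied to the regular $M$-gon.

\begin{prop}\label{prop:hall}
For each integer $M\ge3$ there is a $\beta\in(0,1]$ such that every completely multiplicative function $f$ whose values are $M$th roots of unity satisfies
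\[ \Big|\sum_{a\le N}f(a)\Big|\ll_M N\exp\Bigg(-\beta\sum_{\substack{\ell\le N\text{ prime}\\ f(\ell)\ne1}}\frac1\ell\Bigg). \]
\end{prop}

\section{Proof of Theorem \ref{thm:three}}
An example shows the plan. The order of $2$ modulo $101$ is $100$, and the Aurifeuillian factorization of $\Phi_{100}(2,1)$ is $(101\cdot8101)(5\cdot268501)$. Each of the two factors contains a primitive prime other than $101$, giving three in all. We will find arbitrarily large primes that behave as $101$ does here. Implied constants in this section may depend on $a$ and $b$.

Put $\gamma=a/b$. If $\gamma=\pm\gamma_0^h$, then for odd primes $p\nmid ab$, the order of $\gamma$ is determined by the order of $\gamma_0$ and tends to infinity with it. So we may assume that $a>b>0$ and that $\gamma$ is not a perfect power in $\Q$. Let $\kappa>1$ be the squarefree integer for which $ab/\kappa$ is a square, let $\kappa'$ be the odd part of $\kappa$, and set
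\[ n_0=\begin{cases}\kappa&\text{if }\kappa\equiv1\pmod4,\\ 2\kappa&\text{otherwise.}\end{cases} \]

We first show that $\ord_p(\gamma)$ is an odd multiple of $n_0$ for a positive proportion of primes. By Lemma \ref{lem:abelian} and Kummer theory, $X^{\kappa'}-\gamma$ is irreducible over $\Q(\zeta_{8\kappa'})$. Hence $\Q(\zeta_{8\kappa'},\gamma^{1/\kappa'})$ has an automorphism with
\[ \zeta_{\kappa'}\mapsto\zeta_{\kappa'},\qquad \zeta_8\mapsto\zeta_8^{\,j},\qquad \gamma^{1/\kappa'}\mapsto\zeta_{\kappa'}\gamma^{1/\kappa'}, \]
where we take $j=3$ for odd $\kappa$ and $j=5$ for even $\kappa$. By Chebotarev's theorem, the primes $p\nmid 2ab$ having this automorphism as a Frobenius element have positive density.

Such a prime satisfies $p\equiv1\pmod{\kappa'}$ and $p\equiv j\pmod8$. Moreover, $\gamma$ is not a $q$th power modulo $p$ for any prime $q\mid\kappa'$, so $\kappa'\mid\ord_p(\gamma)$. By quadratic reciprocity, $\gamma$ is a square modulo $p$ exactly when $\kappa\equiv1\pmod4$. In that case $\ord_p(\gamma)$ divides the odd number $(p-1)/2$. Otherwise $\ord_p(\gamma)$ has the same $2$-part as $p-1$, which is $2$ for odd $\kappa$ and $4$ for even $\kappa$. In every case, $\ord_p(\gamma)$ is an odd multiple of $n_0$.

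Now let $x$ be large and put $Z=(\log x)^4$. By Lemma \ref{lem:GM} (with $s=1$) and Proposition \ref{prop:ford}, we can choose one of these primes $p\le x$ so that
\[ n:=\ord_p(\gamma) \]
exceeds $x^{1/3}$ and has no divisor in $(x^{1/3},Zx^{1/3}]$. It suffices to prove that $\omega_n(a,b)\ge3$.

Write $n=\ell_1\ell_2\cdots$ as a product of primes in nondecreasing order, and put $m_i=\ell_1\cdots\ell_i$, with $m_0=1$. We claim that $\ell_i>Zm_{i-1}$ for some $i$. If not, induction on $i$ shows that $(w,Zw]$ contains a divisor of $m_i$ whenever $1\le w<m_i$. Indeed, for $w<m_{i-1}$ this is the induction hypothesis. For $m_{i-1}\le w<\ell_i$ we can take $\ell_i$. For $w\ge\ell_i$ we apply the induction hypothesis to $w/\ell_i$ and multiply by $\ell_i$. Taking $w=x^{1/3}$ contradicts the choice of $p$, which proves the claim. Thus
\begin{equation}\label{eq:gap}
n=uv,\qquad v>1,\qquad \ell:=P^-(v)>u(\log x)^4.
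\end{equation}
Since $x$ is large, $v$ is coprime to $2n_0u$, and $u$ is an odd multiple of $n_0$. In particular $u\ge4$.

Next we recall the Aurifeuillian factorization (cf.\ \cite{Sch}), in a form suited to \eqref{eq:gap}. Write $\zeta_u=\epsilon\zeta'$, where $\zeta'$ has odd order and $\epsilon$ is $1$, $-1$ or $\pm\sqrt{-1}$ according as $\kappa\equiv1$, $3$ or $2\pmod4$. The root $\zeta'$ is a square in $\Q(\zeta_u)$. So is $\epsilon\kappa$, by the evaluation of quadratic Gauss sums and, in the last case, the identity $\pm2\sqrt{-1}=(1\pm\sqrt{-1})^2$. Hence $\zeta_uab$ has its square roots in $\Q(\zeta_u)$. For either square root $\xi$, define
\[ A(\xi)=\frac{\mathrm{N}_{\Q(\zeta_n)/\Q}(a-\xi\zeta_v)}{a^{\phi(n)/2}},\qquad B(\xi)=\frac{\mathrm{N}_{\Q(\zeta_u)/\Q}(a-\xi)}{a^{\phi(u)/2}}. \]
These are positive rational numbers, because both fields are totally complex and $|\xi|<a$. Each is a product of algebraic integers of the shape $\sqrt a-\zeta\sqrt b$, with $\zeta$ a root of unity. So they are positive integers. Since $\zeta_u\zeta_v^2$ is a primitive $n$th root of unity,
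\begin{equation}\label{eq:aurif}
A(\xi)A(-\xi)=\Phi_n(a,b),\qquad B(\xi)B(-\xi)=\Phi_u(a,b).
\end{equation}

No primitive prime factor $r$ of $a^n-b^n$ divides both $A(\xi)$ and $A(-\xi)$. To see this, suppose one does, and fix a prime $\mathfrak r$ of $\Q(\zeta_n)$ above $r$. There are automorphisms $\sigma,\tau$ with $\sigma(\xi\zeta_v)\equiv a$ and $\tau(\xi\zeta_v)\equiv-a\pmod{\mathfrak r}$. Squaring gives $\sigma(\zeta_u\zeta_v^2)\equiv\tau(\zeta_u\zeta_v^2)$. As $r\nmid n$, this forces $\sigma=\tau$, whence $r\mid2a$. That is impossible, since $r>n$ and $r\nmid a$.

It is now enough to show that, for each choice of $\xi$, some primitive prime factor other than $p$ divides $A(\xi)$. Suppose this fails. By Lemma \ref{lem:cyclo},
\[ A(\xi)=\delta p^e,\qquad\text{with integers } 1\le\delta\le n,\quad 0\le e\ll n. \]
Let $z_1,\dots,z_{\phi(u)}$ be the images of $\xi/a$ under $\mathrm{Gal}(\Q(\zeta_u)/\Q)$. All have absolute value $\rho:=\sqrt{b/a}<1$. Since $\gcd(u,v)=1$,
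\[ A(\xi)=a^{\phi(n)/2}\prod_i\Phi_v(1,z_i)=a^{\phi(n)/2}\prod_{d\mid v}\prod_i(1-z_i^d)^{\mu(v/d)}. \]
For $d=1$ we have $\prod_i(1-z_i)=B(\xi)a^{-\phi(u)/2}$. Put $E=\frac12(\phi(n)-\mu(v)\phi(u))$, a positive integer. Taking logarithms of absolute values gives
\[ \Lambda:=\log\delta+e\log p-E\log a-\mu(v)\log B(\xi)=\sum_{\substack{d\mid v\\ d>1}}\mu(v/d)\sum_i\log|1-z_i^d|. \]
Every $d$ on the right is at least $\ell$, so
\[ |\Lambda|\ll u\rho^\ell\le\ell\rho^\ell. \]
By \eqref{eq:aurif} and Lemma \ref{lem:cyclo}, both $A(\xi)$ and $B(\xi)$ are coprime to $a$. As $a>1$ and $E>0$, it follows that $\Lambda\ne0$. The coefficients of $\Lambda$ are $O(x)$, while $\delta,p\le x$ and $B(\xi)\le(2\sqrt a)^u$. Proposition \ref{prop:baker} therefore gives
\[ \log(1/|\Lambda|)\ll u(\log x)^3. \]
The two estimates together yield $\ell\ll u(\log x)^3$, which contradicts \eqref{eq:gap} for large $x$. Theorem \ref{thm:three} follows.

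\section{Proof of Theorem \ref{thm:many}}
We first reduce the theorem to three estimates, which are then proved in \S\S\ref{sec:biased}--\ref{sec:order}. Implied constants in this section depend only on $K$, unless subscripts indicate further dependence.

Let $k$ be given by Proposition \ref{prop:maynard} for $m=2K+1$. Fix distinct primes $q_1,\dots,q_{k-1}\equiv1\pmod{k!}$, let $M$ be their product, and put
\[ L_0(t)=t,\qquad L_i(t)=2q_it+1\quad(1\le i\le k-1). \]
These forms are admissible. Modulo a prime not exceeding $k$, they all take the value $-1$ at $t=-1$. Modulo a larger prime, their product has at most $k$ roots.

Let $c_0,\eta$ be the constants from Proposition \ref{prop:maynard}. Let $\mathcal T$ be the set of integers $t\in[x,2x)$ for which $P^-(L_0(t)\cdots L_{k-1}(t))\ge x^\eta$ and at least $2K$ of $L_1(t),\dots,L_{k-1}(t)$ are prime. For all large integers $x$,
\begin{equation}\label{eq:T}
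\#\mathcal T\ge c_0\,x/(\log x)^k.
\end{equation}

Take $c=\beta/12$, where $\beta$ is attached to $M$ by Proposition \ref{prop:hall}. Let $\mathcal E$ be the set of $a\in(b,N]$, coprime to $b$, for which $\omega_n(a,b)\ge K$ holds only finitely often. We assume that $N$ is large in terms of $K$ and that
\begin{equation}\label{eq:E}
\#\mathcal E\ge N/(\log N)^c,
\end{equation}
and we derive a contradiction. From now on $N$ and $b$ are fixed, and $x$ is large in terms of $K$, $N$ and $b$.

Let $X$ be the group of completely multiplicative functions on $\{1,\dots,N\}$ whose values are $M$th roots of unity. For $1\le i\le k-1$, let $X_i$ be the subgroup of those whose values are $q_i$th roots of unity. Because the $q_i$ are distinct primes,
\[ X=X_1\times\dots\times X_{k-1}. \]
Call $f\in X$ \textsf{biased} if
\[ \Big|\sum_{a\in\mathcal E}f(a)\Big|\ge\frac{\#\mathcal E}{2M}. \]
Let $Y_i$ be the set of $f\in X_i$ such that, for some $1\le j<q_i$, the power $f^j$ is the $i$th component of a biased function. Our first estimate (\S\ref{sec:biased}) is
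\begin{equation}\label{eq:Y}
\#Y_i/\#X_i\ll(\log N)^{-1/6}.
\end{equation}

Whenever $i\ge1$, $t\in[x,2x)$ and $L_i(t)$ is prime, choose a Dirichlet character $\chi_{i,t}$ of order $q_i$ modulo $L_i(t)$. Its restriction to $\{1,\dots,N\}$ lies in $X_i$, and whether it lies in $Y_i$ does not depend on the choice. The other two estimates are as follows.
\begin{enumerate}
\item[(I)] The number of $t\in\mathcal T$ for which some $\chi_{i,t}$ restricts to an element of $Y_i$ is $O((\log N)^{-1/6}x/(\log x)^k)$. (See \S\ref{sec:sieve}.)
\item[(II)] Put $s=\lceil2/\eta\rceil$. For all but $O_{N,b}(x^{1-\eta/2})$ values of $t\in\mathcal T$, there are only $O((\log N)^s)$ positive integers $a\le N$ such that $t\nmid\ord_p(a/b)$ for some prime $p\in\{L_1(t),\dots,L_{k-1}(t)\}$. (See \S\ref{sec:order}.)
\end{enumerate}

Grant these for the moment. By \eqref{eq:T}, some $t\in\mathcal T$ is neither counted in (I) nor exceptional in (II). Choose a set $I$ of $2K$ indices $i\ge1$ for which $p_i:=L_i(t)$ is prime. Write $\chi_i=\chi_{i,t}$ and $M_I=\prod_{i\in I}q_i$.

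Consider the $M_I$ products $\chi=\prod_{i\in I}\chi_i^{j_i}$ with $0\le j_i<q_i$. If some $j_i\ne0$, then $\chi$ is not biased, because its $i$th component is $\chi_i^{j_i}$ and $\chi_i\notin Y_i$. By orthogonality,
\begin{align*}
\#\{a\in\mathcal E:\chi_i(a)=\chi_i(b)\text{ for all }i\in I\}
&=\frac1{M_I}\sum_\chi\overline{\chi(b)}\sum_{a\in\mathcal E}\chi(a)\\
&\ge\frac{\#\mathcal E}{M_I}\Big(1-\frac{M_I}{2M}\Big)\ge\frac{\#\mathcal E}{2M}.
\end{align*}
For each $a$ counted here and each $i\in I$, the ratio $a/b$ is a $q_i$th power modulo $p_i$. Hence $\ord_{p_i}(a/b)$ divides $(p_i-1)/q_i=2t$. By \eqref{eq:E} and (II), at least one of these $a$ also has $t\mid\ord_{p_i}(a/b)$ for every $i\in I$. For this $a$, each of the $2K$ orders is $t$ or $2t$, so at least $K$ of them agree.

We have found $a\in\mathcal E$ and $n\ge x$ with $\omega_n(a,b)\ge K$. But $\mathcal E$ is finite, and each of its elements admits only finitely many such $n$. For large $x$, this is a contradiction.

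\subsection{Counting biased functions}\label{sec:biased}
Put $\lambda=\#\mathcal E/(2MN)$, so that $(\log N)^{-c}\ll\lambda<1$. Choose a maximal family $g_1,\dots,g_R$ of biased functions subject to
\[ \Big|\sum_{a\le N}g_j(a)\overline{g_{j'}(a)}\Big|\le\tfrac12\lambda^2N\qquad(j\ne j'). \]
For suitable complex numbers $\epsilon_j$ of modulus $1$, we have $\sum_{a\in\mathcal E}\sum_j\epsilon_jg_j(a)\ge R\lambda N$. As in the Hal\'asz--Montgomery inequality, Cauchy--Schwarz gives
\[ (R\lambda N)^2\le N\sum_{a\le N}\Big|\sum_j\epsilon_jg_j(a)\Big|^2\le RN^2+\tfrac12R^2\lambda^2N^2. \]
Therefore $R\le2/\lambda^2\ll(\log N)^{1/6}$.

For $f,g\in X$, let $D(f,g)$ be the sum of $1/\ell$ over the primes $\ell\le N$ with $f(\ell)\ne g(\ell)$. If $f$ is biased, maximality provides a $j$ with $|\sum_{a\le N}f(a)\overline{g_j(a)}|>\frac12\lambda^2N$. Extend $f\overline{g_j}$ by the value $1$ at primes exceeding $N$. Proposition \ref{prop:hall} then gives
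\[ D(f,g_j)\le\frac{2c}{\beta}\log\log N+O(1)\le\frac13\log\log N. \]
The same bound holds for the $i$th components of $f$ and $g_j$, since these agree wherever $f$ and $g_j$ do.

Now fix $g\in X_i$. The values of an element of $X_i$ at the primes $\ell\le N$ can be chosen freely. Since $q_i\ge3$, Mertens' theorem gives
\[ \frac1{\#X_i}\sum_{f\in X_i}\exp(-D(f,g))=\prod_{\ell\le N}\Big(\frac1{q_i}+\Big(1-\frac1{q_i}\Big)\exp(-1/\ell)\Big)\ll(\log N)^{-2/3}. \]
So the proportion of $f\in X_i$ with $D(f,g)\le\frac13\log\log N$ is $O((\log N)^{-1/3})$. Letting $g$ run over the $i$th components of $g_1,\dots,g_R$, we see that the $i$th components of biased functions make up a proportion $O((\log N)^{-1/6})$ of $X_i$. Each map $f\mapsto f^j$ with $1\le j<q_i$ permutes $X_i$, and \eqref{eq:Y} follows.

\subsection{Discarding primes with characters in $Y_i$}\label{sec:sieve}
Fix $i\ge1$ and write $q=q_i$. Let $F$ be generated over $\Q$ by $\zeta_q$ and the $q$th roots of the primes up to $N$. Put $G=\mathrm{Gal}(F/\Q)$ and $H=\mathrm{Gal}(F/\Q(\zeta_q))$. By Lemma \ref{lem:abelian} and Kummer theory, sending $\sigma$ to the function $a\mapsto\sigma(a^{1/q})/a^{1/q}$ identifies $H$ with $X_i$. Thus $H$ is abelian of index $q-1$, however large $N$ may be.

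An element of $G$ that sends $\zeta_q$ to $\zeta_q^j$ acts on $H$ by conjugation as $f\mapsto f^j$. This has two consequences. First, $Y_i$ is a union of conjugacy classes of $G$. Second, taking $j=2$ shows that $H$ is the commutator subgroup of $G$, so that $F\cap\Q(\zeta_d)=\Q$ whenever $q\nmid d$.

A prime $p>\max\{N,q\}$ has its Frobenius elements in $H$ exactly when $p\equiv1\pmod{2q}$. They are then given by $q$th power residue symbols, that is, by characters of order $q$ modulo $p$. Let $\mathcal A$ be the set of $t\in[x,2x)$ for which $L_i(t)$ is prime and $\chi_{i,t}$ restricts to an element of $Y_i$. Then $t\mapsto L_i(t)$ is a bijection from $\mathcal A$ to the set of primes in $(2qx,4qx]$ with Frobenius class in $Y_i$. The expected size of $\mathcal A$ is
\[ W:=\frac{\#Y_i}{(q-1)\#X_i}\big(\pi(4qx)-\pi(2qx)\big)\ll(\log N)^{-1/6}\frac{x}{\log x}, \]
by \eqref{eq:Y}.

We sieve $\mathcal A$ by the primes $r$ with $2M<r<z$, where $z=x^{\min\{\eta,1/(2q)\}}$. Modulo such an $r$, our $k$ forms have $k$ distinct roots. Each element of $\mathcal A\cap\mathcal T$ avoids the roots of the $k-1$ forms other than $L_i$, and each of those roots corresponds to a reduced class for $L_i(t)$. For squarefree $d$ composed of $\nu(d)$ sieving primes, write
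\[ \#\Big\{t\in\mathcal A: d\mid\prod_{j\ne i}L_j(t)\Big\}=\frac{(k-1)^{\nu(d)}}{\phi(d)}W+R_d. \]
Let $\Delta_d$ be the largest absolute difference between $W/\phi(d)$ and the number of elements of $L_i(\mathcal A)$ in a reduced class modulo $d$. Then $|R_d|\le k^{\nu(d)}\Delta_d$.

Proposition \ref{prop:MM}, with $h=q-1$ and $\theta=1/q$, gives $\sum_{d<z^2}\Delta_d\ll_{N,J}x/(\log x)^J$ for every $J$. Trivially, $\Delta_d\ll x/\phi(d)$. Taking $J$ large and using Cauchy--Schwarz,
\[ \sum_{d<z^2}3^{\nu(d)}|R_d|\ll\Bigg(x\sum_{d<z^2}\frac{(3k)^{2\nu(d)}}{\phi(d)}\Bigg)^{1/2}\Bigg(\sum_{d<z^2}\Delta_d\Bigg)^{1/2}\ll_N\frac{x}{(\log x)^{k+1}}. \]
Selberg's sieve \cite[Theorem 4.1]{HR} now yields
\begin{align*}
\#(\mathcal A\cap\mathcal T)&\ll W\prod_{2M<r<z}\Big(1-\frac{k-1}{r-1}\Big)+\sum_{d<z^2}3^{\nu(d)}|R_d|\\
&\ll(\log N)^{-1/6}\frac{x}{(\log x)^k}+O_N\Big(\frac{x}{(\log x)^{k+1}}\Big).
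\end{align*}
The constant multiplying the first term is independent of $N$, because $z$ and the local densities are. The second term is smaller than the first once $x$ is large. Summing over $i$ proves (I).

\subsection{Making the order divisible by $t$}\label{sec:order}
Put $y=4Mx^{1-\eta}$. Call a prime $p>\max\{N,b\}$ \textsf{degenerate} if some $s$ multiplicatively independent members of $\{a/b:1\le a\le N\}$ generate a subgroup of $\mathbb F_p^\times$ of order at most $y$. Since $1/s\le\eta/2$, Lemma \ref{lem:GM} bounds the number of degenerate primes by
\[ O_{N,b}(y^{1+1/s})=O_{N,b}(x^{1-\eta/2}). \]
The exceptional $t$ in (II) are those for which some $L_i(t)$ is a degenerate prime.

Let $t\in\mathcal T$ be nonexceptional, and let $p=L_i(t)$ be prime, with $i\ge1$. Suppose that $t\nmid\ord_p(a/b)$. Since $t\mid p-1$, some prime $r\mid t$ divides $(p-1)/\ord_p(a/b)$. Thus $a/b$ is an $r$th power modulo $p$. As $P^-(t)\ge x^\eta$, there are at most $2/\eta$ choices for $r$, and the group of $r$th powers has order $(p-1)/r\le y$.

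Fix $p$ and $r$. Because $p$ is not degenerate, the ratios $a/b$ with $1\le a\le N$ that are $r$th powers modulo $p$ generate a subgroup of $\Q_{>0}$ of rank less than $s$. The corresponding integers $a$ then generate a group of rank at most $s$. An element of such a group is determined by its valuations at a suitable set of at most $s$ primes. Hence there are at most $(1+\log N/\log2)^s$ of these $a$. Summing over the $O(1)$ pairs $p,r$ proves (II), and with it Theorem \ref{thm:many}.

\begin{rmk}\label{rmk:primes}
Every finite set $\mathcal S$ of more than $M(1+4Ks/\eta)$ primes contains a pair $a>b$ with $\omega_n(a,b)\ge K$ for infinitely many $n$. To see this, put $N=\max\mathcal S$, and take $t\in\mathcal T$ that is nonexceptional in \S\ref{sec:order} for every $b\in\mathcal S$. Define $I$, $p_i$ and $\chi_i$ as before. The vector $(\chi_i(a))_{i\in I}$ is constant on some $\mathcal S'\subseteq\mathcal S$ with $\#\mathcal S'>1+4Ks/\eta$. Let $b=\min\mathcal S'$. The ratios $a/b$ with $a\in\mathcal S'\setminus\{b\}$ are multiplicatively independent, so each of the at most $4K/\eta$ pairs $p_i,r$ excludes fewer than $s$ of them. Some ratio therefore has order $t$ or $2t$ modulo every $p_i$. As $x\to\infty$, one pair $a,b$ must recur infinitely often.
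\end{rmk}

\begin{thebibliography}{99}

\bibitem{BW} A. Baker and G. W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. \textbf{442} (1993), 19--62.

\bibitem{BP} R. C. Baker and P. Pollack, \emph{Bounded gaps between primes with a given primitive root, II}, Forum Math. \textbf{28} (2016), 675--687.

\bibitem{BV} G. D. Birkhoff and H. S. Vandiver, \emph{On the integral divisors of $a^n-b^n$}, Ann. of Math. (2) \textbf{5} (1904), 173--180.

\bibitem{EM} P. Erd\H{o}s and M. R. Murty, \emph{On the order of $a \pmod p$}, Number theory (Ottawa, 1996), CRM Proc. Lecture Notes, vol. 19, Amer. Math. Soc., 1999, pp. 87--97.

\bibitem{Ford} K. Ford, \emph{The distribution of integers with a divisor in a given interval}, Ann. of Math. (2) \textbf{168} (2008), 367--433.

\bibitem{GM} R. Gupta and M. R. Murty, \emph{A remark on Artin's conjecture}, Invent. Math. \textbf{78} (1984), 127--130.

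\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, London, 1974.

\bibitem{Hall} R. R. Hall, \emph{A sharp inequality of Hal\'asz type for the mean value of a multiplicative arithmetic function}, Mathematika \textbf{42} (1995), 144--157.

\bibitem{Jas} M. Jaswal, \emph{The largest prime factor of $a^n-b^n$ exceeds $n^{3/2-\varepsilon}$ for almost all $n$}, preprint (2026), arXiv:2612.21348.

\bibitem{May} J. Maynard, \emph{Dense clusters of primes in subsets}, Compos. Math. \textbf{152} (2016), 1517--1554.

\bibitem{MM} M. R. Murty and V. K. Murty, \emph{A variant of the Bombieri--Vinogradov theorem}, Number theory (Montreal, 1985), CMS Conf. Proc., vol. 7, Amer. Math. Soc., 1987, pp. 243--272.

\bibitem{Pom} C. Pomerance, \emph{Cyclotomic primes}, arXiv:2411.04213.

\bibitem{Sch} A. Schinzel, \emph{On primitive prime factors of $a^n-b^n$}, Proc. Cambridge Philos. Soc. \textbf{58} (1962), 555--562.

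\bibitem{St75} C. L. Stewart, \emph{The greatest prime factor of $a^n-b^n$}, Acta Arith. \textbf{26} (1975), 427--433.

\bibitem{St13} C. L. Stewart, \emph{On divisors of Lucas and Lehmer numbers}, Acta Math. \textbf{211} (2013), 291--314.

\bibitem{Th} J. Thorner, \emph{Bounded gaps between primes in Chebotarev sets}, Res. Math. Sci. \textbf{1} (2014), Art. 4.

\bibitem{Zs} K. Zsigmondy, \emph{Zur Theorie der Potenzreste}, Monatsh. Math. Phys. \textbf{3} (1892), 265--284.

\end{thebibliography}
\end{document}
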